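\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Np}{\mathbb N[1/p]}

\begin{document}

\title[Witt vectors and bounds on symbolic powers]{Witt vectors and bounds on symbolic powers in regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof, in all characteristics, of the uniform containment of symbolic powers in ordinary powers due to Ein--Lazarsfeld--Smith, Hochster--Huneke and Ma--Schwede. Two short computations with Witt vectors take the place of perfectoid spaces and big Cohen--Macaulay algebras.
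\end{abstract}

\maketitle

\section{Introduction}

This note gives a short, self-contained proof of the following theorem.

\begin{mainthm}[Theorem \ref{thm.main}]
Let $R$ be a Noetherian regular ring, let $h\geq 1$, and let $I\subseteq R$ be a radical ideal whose minimal primes have height at most $h$. Then
\[
I^{(hn)}\subseteq I^n\qquad\text{for every } n\geq 1.
\]
\end{mainthm}

Here $I^{(N)}$ consists of the elements of $R$ that lie in $Q^NR_Q$ for every minimal prime $Q$ of $I$.

Following Swanson's work on linear bounds \cite{Swa}, the theorem was proved by Ein--Lazarsfeld--Smith \cite{ELS} for smooth complex varieties and by Hochster--Huneke \cite{HH02} for regular rings containing a field. Ma--Schwede \cite{MS} settled the mixed characteristic case, for rings with reduced formal fibers, by developing a theory of perfectoid test ideals. Murayama \cite{Mur1} removed the hypothesis on formal fibers, and also proved versions for non-radical ideals that we do not pursue. What is new here is the proof.

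\subsection{Roots in big Cohen--Macaulay algebras}
The simplest earlier proof that we know is Murayama's closure-theoretic one \cite{Mur1,Mur2}, which develops a sketch in \cite[p.~353]{HH02}. We borrow its outline. Given $u\in I^{(hn)}$, one has $cu\in J^{hn}$ for an ideal $J\subseteq I$ with $h$ generators and a nonzerodivisor $c$ on $R/I$. One then looks for an algebra $B$ with three properties.
\begin{itemize}
\item[(A)] \textbf{Flatness:} $B$ is faithfully flat over $R$.
\item[(B)] \textbf{Roots:} $u$ has an $n$th root in $B$.
\item[(C)] \textbf{Brian\c con--Skoda:} $cu\in J^{hn}$ forces $cu^{1/n}\in JB$.
\end{itemize}
By flatness $u^{1/n}\in IB$, and so $u\in I^nB\cap R=I^n$.

The difficulty is to produce $B$. In mixed characteristic Murayama combines Heitmann's Brian\c con--Skoda theorem for extended plus closure \cite{Hei}, a theorem of Jiang proved by perfectoid methods \cite{Jia}, and R.G.'s construction of big Cohen--Macaulay algebras from closure operations \cite{RG}. Property (C) can also be derived from weakly functorial big Cohen--Macaulay algebras \cite{RS,Sch}, whose existence in mixed characteristic again rests on perfectoid theory.

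\subsection{Roots in Witt vectors}
We show that it suffices to have $p$-power roots, and to have them only modulo a power $\m^L$ of the maximal ideal. A suitable $B$ can then be written down. If $(R,\m)$ has residue characteristic $p$, its completion is defined by a single equation $p=f$ in a power series ring over a Cohen ring. We take $B$ to be a quotient of $W(C)/(p-f)$, where $W(C)$ is the ring of Witt vectors of a perfect ring $C$. An element $g$ is congruent modulo $p-f$ to a Teichm\"uller lift $[z]$ exactly when
\begin{equation}\tag{$\dagger$}\label{eq.key}
[z]+pw=g+fw
\end{equation}
for some $w$. The left side has Witt coordinates $(z,w_0^p,w_1^p,\dots)$, while on the right side $w$ is multiplied by the small element $f$. We use this twice. In Section \ref{sec.roots} we treat $w$ as unknown, and find that \eqref{eq.key} defines a flat extension. This gives versions of (A) and (B). In Section \ref{sec.BS} we use \eqref{eq.key} to improve a bound on $w$ step by step, which gives a version of (C). Section \ref{sec.bounds} deduces the Main Theorem.

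Everything we quote is textbook material on Witt vectors and commutative algebra. In particular we do not assume the theorem in equal characteristic. Since our value of $L$ does not depend on $p$, characteristic zero follows by linear algebra, without Artin approximation.

Although no perfectoid theory is used, several ideas come from it. The ring $W(C)/(p-f)$ is modeled on the usual perfectoid cover of a regular local ring, compare \cite[Proposition 5.2]{Bha}. Theorem \ref{thm.roots} is a truncated form of Andr\'e's flatness lemma \cite{And}, and adjoining a quotient by $p-f$ is the idea of the prismatic proof of that lemma by Bhatt--Scholze \cite[Theorem 7.14]{BS}. The filtration in Section \ref{sec.BS} is a variant of the Gauss norms on Witt vectors \cite{Ked} and of the angular powers of Gabber--Ramero \cite{GR}. The pigeonhole count at the end of Section \ref{sec.BS} and the removal of $\varepsilon$ in Section \ref{sec.bounds} are familiar from tight closure \cite{HH90,HH02}.

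\section{Witt vectors and \texorpdfstring{$p$}{p}-power roots}\label{sec.roots}

In this section we construct $B$. We first list the standard facts that we need. Let $D$ be an $\mathbb F_p$-algebra. Its ring of Witt vectors $W(D)$ consists of the sequences $(a_0,a_1,\dots)$ in $D$, is functorial in $D$, and has the following properties \cite[Chapitre IX, \S1]{Bou}.
\begin{itemize}
\item[(W1)] The $i$th coordinates of $a+b$ and $ab$ are universal integer polynomials in the $a_j$ and $b_j$. Give $a_j$ and $b_j$ degree $p^j$. Then the first polynomial is homogeneous of degree $p^i$, and the second is homogeneous of degree $p^i$ in the $a_j$ and in the $b_j$ separately.
\item[(W2)] The map $z\mapsto[z]=(z,0,0,\dots)$ is multiplicative, and
\[
[z]+p\cdot(w_0,w_1,\dots)=(z,w_0^p,w_1^p,\dots).
\]
\item[(W3)] Suppose that $D$ is \emph{perfect}, that is, its Frobenius is bijective. Then $p$ is a nonzerodivisor on $W(D)$, and two vectors are congruent modulo $p^L$ if and only if their first $L$ coordinates agree. In particular $W(D)/p=D$.
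\end{itemize}
In a perfect ring, $z^s$ makes sense for every $s$ in the set $\Np$ of nonnegative rational numbers whose denominator is a power of $p$.

We use three facts about flatness.
\begin{itemize}
\item[(F1)] Let $S\to P$ be a flat local map of Noetherian local rings. The quotient of $P$ by a sequence of nonunits that is regular on the closed fiber is flat over $S$ \cite[Corollary to Theorem 22.5]{Mat}.
\item[(F2)] If $p$ is a nonzerodivisor on a ring $A$ and on an $A$-module $M$, and $M/p$ is flat over $A/p$, then $M/p^L$ is flat over $A/p^L$ \cite[Theorem 22.3]{Mat}.
\item[(F3)] If $S\to B$ is faithfully flat, $\fa\subseteq S$ is an ideal and $c\in S$, then $\fa B:c=(\fa:c)B$ and $\fa B\cap S=\fa$ \cite[Theorems 7.4 and 7.5]{Mat}.
\end{itemize}

\begin{setting}\label{setting}
Let $(R,\m)$ be a regular local ring of dimension $d$ whose residue field $k_0$ has characteristic $p>0$. Let $k$ be an algebraic closure of $k_0$, and fix $L\geq1$. By Cohen's theory \cite[Theorems 29.1 and 29.2]{Mat}, there is a complete discrete valuation ring $\Lambda$ with uniformizer $p$ and residue field $k_0$, together with local maps $\Lambda\to\widehat R$ and $\Lambda\to W(k)$ that induce the natural maps on residue fields.

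A regular system of parameters gives a surjection $\Lambda[[x_1,\dots,x_d]]\to\widehat R$. Since $p\in\m$, its kernel contains $p-f$ for some $f\in(x)=(x_1,\dots,x_d)$. The quotient by $p-f$ is a regular local ring of dimension $d$, hence a domain, and so it equals $\widehat R$. After discarding the terms of $f$ of degree at least $L$, we have
\[
R/\m^L=A/\big((p-f)+(x)^L\big),\qquad A=\Lambda[x_1,\dots,x_d],\quad f\in(x)A.
\]

For every algebra $D$ over $k[x]=k[x_1,\dots,x_d]$, we make $W(D)$ an $A$-algebra through $\Lambda\to W(k)$ and $x_i\mapsto[x_i]$. For a perfect $k[x]$-algebra $C$ we put
\[
B=W(C)\otimes_AR/\m^L=W(C)/\big((p-f)+([x_1],\dots,[x_d])^L\big),
\]
and we write $z^\sharp\in B$ for the image of $[z]$. The map $z\mapsto z^\sharp$ is multiplicative, and $\m B=(x_1^\sharp,\dots,x_d^\sharp)$.
\end{setting}

\begin{theorem}\label{thm.roots}
In Setting \ref{setting}, let $g_1,\dots,g_r\in R$. There is a perfect $k[x]$-algebra $C$ such that
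\begin{itemize}
\item[(A)] $B$ is faithfully flat over $R/\m^L$, and
\item[(B)] the image of each $g_j$ in $B$ is $z_j^\sharp$ for some $z_j\in C$.
\end{itemize}
\end{theorem}

\begin{proof}
Represent the class of $g_j$ in $R/\m^L$ by an element of $A$, again called $g_j$. Let $P$ be the polynomial ring over $k[x]$ in variables $t_{j,i}$, for $1\leq j\leq r$ and $1\leq i<L$. In $W(P)$, set
\[
w_j=(t_{j,1},\dots,t_{j,L-1},0,0,\dots)\qquad\text{and write}\qquad g_j+fw_j=(a_{j,0},a_{j,1},\dots).
\]
The map $W(P)\to W(P/(x))$ kills every $[x_i]$, so it kills $f$ and sends $g_j$ into $W(k)$. Hence $a_{j,i}\equiv\lambda_{j,i}^p$ modulo $(x)$ for some $\lambda_{j,i}\in k$, and
\[
t_{j,i}^p-a_{j,i}\equiv(t_{j,i}-\lambda_{j,i})^p\pmod{(x)}\qquad(1\leq j\leq r,\ 1\leq i<L).
\]
Let $\fn\subseteq P$ be the maximal ideal generated by $(x)$ and the $t_{j,i}-\lambda_{j,i}$. The elements just displayed form a regular sequence on $P_\fn/(x)$. By (F1), the local ring
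\[
D=P_\fn/(t_{j,i}^p-a_{j,i}\mid 1\leq j\leq r,\ 1\leq i<L)
\]
is flat over $k[x]_{(x)}$, and hence over $k[x]$.

Let $C=\varinjlim(D\to D\to\cdots)$ be the direct limit along Frobenius, viewed as a $D$-algebra through the initial term. It is perfect. The map from $k[x]$ to the $e$th term is the $e$th Frobenius of $k[x]$ followed by $k[x]\to D$, and both of these are flat. So $C$ is flat over $k[x]$, and hence over $A/p=k_0[x]$. By (W3) and (F2), $W(C)/p^L$ is flat over $A/p^L$. Since $p^L\in\m^L$, base change shows that $B$ is flat over $R/\m^L$. The residue map $D\to k$ extends to $C$, so $B/\m B=C/(x)C\neq0$. This proves (A).

Let $z_j$ be the image of $a_{j,0}$ in $C$. By (W2),
\[
[z_j]+pw_j=(a_{j,0},t_{j,1}^p,\dots,t_{j,L-1}^p,0,\dots)
\]
in $W(C)$. By the equations defining $D$, this has the same first $L$ coordinates as $g_j+fw_j$. Thus $g_j\equiv[z_j]+(p-f)w_j$ modulo $p^L$ by (W3), which proves (B).
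\end{proof}

\section{The Brian\c con--Skoda property}\label{sec.BS}

Our aim here is the following form of (C). The exponent $h/N$ has to be increased slightly, and the conclusion holds modulo a smaller power of $\m$.

\begin{theorem}\label{thm.BS}
In Setting \ref{setting}, let $C$ be a perfect $k[x]$-algebra. Let $J\subseteq R$ be an ideal with $JB=(\eta_1^\sharp,\dots,\eta_h^\sharp)$ for some $\eta_j\in C$, and let $N,\ell\geq1$ be integers. If $z\in C$ and $z^\sharp\in J^NB$, then
\[
(z^s)^\sharp\in(J+\m^\ell)B\qquad\text{for all $s\in\Np$ with}\quad s\geq\frac hN+\frac{\ell+d}{L}.
\]
\end{theorem}

The proof uses a filtration of $W(C)$. By a \emph{monomial} we mean an expression $\eta^\alpha x^\beta$ with $\alpha\in\Np^h$ and $\beta\in\Np^d$. Its \emph{weight} is
\[
\frac{\alpha_1+\dots+\alpha_h}{N}+\frac{\beta_1+\dots+\beta_d}{L}.
\]
For real $r\geq0$, let $\fa_r\subseteq C$ be the ideal generated by the monomials of weight at least $r$. Then $\fa_0=C$ and $\fa_r\fa_{r'}\subseteq\fa_{r+r'}$, and the Frobenius automorphism of $C$ carries $\fa_r$ onto $\fa_{pr}$. Define
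\[
F_r=\{(a_0,a_1,\dots)\in W(C)\mid a_i\in\fa_{p^ir}\text{ for all }i\}.
\]
These sets decrease as $r$ grows, and $F_0=W(C)$.

\begin{lemma}\label{lem.filtration}
The following hold for all $r,r'\geq0$.
\begin{enumerate}
\item $F_r$ is an ideal, and $F_rF_{r'}\subseteq F_{r+r'}$.
\item For $z\in C$ and $w\in W(C)$, we have $[z]+pw\in F_r$ if and only if $z\in\fa_r$ and $w\in F_r$.
\item The ideal $F_rB$ is generated by the elements $\mu^\sharp$, where $\mu$ runs over the monomials of weight at least $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (W1), $F_r+F_r\subseteq F_r$ and $F_rF_{r'}\subseteq F_{r+r'}$. Taking $r'=0$ shows that $F_r$ is an ideal.

(2) This follows from (W2), because $w_i^p\in\fa_{p^{i+1}r}$ if and only if $w_i\in\fa_{p^ir}$.

(3) Let $M\subseteq F_r$ be the ideal generated by the corresponding lifts $[\mu]$. Its image in $W(C)/p=C$ is $\fa_r$. So every element of $F_r$ has the form $m+pw$ with $m\in M$. Then $pw\in F_r$, and $w\in F_r$ by (2). Thus $F_r=M+pF_r$. Iterating gives $F_r=M+p^LF_r$, and $p^L=0$ in $B$.
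\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.BS}]
The hypothesis $z^\sharp\in J^NB$ says that
\[
[z]+pw=g+fw
\]
for some $w\in W(C)$ and some $g\in([\eta_1],\dots,[\eta_h])^N+([x_1],\dots,[x_d])^L$. Since $[\eta_j]\in F_{1/N}$ and $[x_i]\in F_{1/L}$, Lemma \ref{lem.filtration}(1) gives $g\in F_1$ and $f\in F_{1/L}$.

Suppose that $w\in F_{i/L}$ for an integer $0\leq i<L$. Then $g+fw\in F_{(i+1)/L}$, so $z\in\fa_{(i+1)/L}$ and $w\in F_{(i+1)/L}$ by Lemma \ref{lem.filtration}(2). Starting from $w\in F_0$, after $L$ steps we reach $z\in\fa_1$. Taking a power and then a $p$-power root gives $z^s\in\fa_s$, and so $[z^s]\in F_s$.

By Lemma \ref{lem.filtration}(3), it remains to check that $\mu^\sharp\in(J+\m^\ell)B$ for each monomial $\mu=\eta^\alpha x^\beta$ of weight at least $s$. If some $\alpha_j\geq1$, then $\mu^\sharp\in JB$. Otherwise $\sum\alpha_j\leq h$, which forces $\sum\beta_i\geq\ell+d$. Then $\sum\lfloor\beta_i\rfloor\geq\ell$, and $\mu^\sharp\in\m^\ell B$.
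\end{proof}

\section{Bounds on symbolic powers}\label{sec.bounds}

We first run the argument from the introduction modulo a power of the maximal ideal. There is no restriction on the characteristic in this section.

\begin{proposition}\label{prop.finite}
Let $(R,\m)$ be a regular local ring of dimension $d$, let $h,n,\ell\geq1$, and put $L=2n\ell(\ell+d)$. Let $J=(y_1,\dots,y_h)\subseteq R$, let $c,u\in R$, and put $\fb=(J+\m^\ell):c$. Then
\[
cu\in J^{hn}+\m^L\quad\Longrightarrow\quad u\in\fb^n+\m^\ell.
\]
\end{proposition}

\begin{proof}
The hypothesis gives $u\in\fb$, so we may assume that $n\geq2$.

\smallskip
\noindent\emph{Case 1: $R/\m$ has characteristic $p>0$.}
Apply Theorem \ref{thm.roots} to $y_1,\dots,y_h,c,u$, and write $c=\gamma^\sharp$ and $u=\tau^\sharp$ in $B$. Choose $s\in\Np$ such that $\varepsilon=ns-1$ satisfies
\[
\frac1{2\ell}\leq\varepsilon\leq\frac1\ell.
\]
Then $s\leq 2/n\leq1$, and $s\geq\frac1n+\frac1{2n\ell}=\frac h{hn}+\frac{\ell+d}L$. Since $(\gamma\tau)^\sharp=cu\in J^{hn}B$, Theorem \ref{thm.BS} gives
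\[
c\cdot(\tau^s)^\sharp=(\gamma^{1-s})^\sharp\cdot\big((\gamma\tau)^s\big)^\sharp\in(J+\m^\ell)B.
\]
We may apply (F3) to any ideal of $R$ containing $\m^L$. It gives $(\tau^s)^\sharp\in\fb B$. Taking $n$th powers,
\[
u\cdot(\tau^\varepsilon)^\sharp\in\fb^nB.
\]
Suppose that $u\notin\fb^n+\m^\ell$. Then $(\fb^n+\m^\ell):u\subseteq\m$, so $(\tau^\varepsilon)^\sharp\in\m B$ by (F3). Since $\ell\varepsilon\leq1$, the $\ell$th power of this element divides $\tau^\sharp=u$. Hence $u\in\m^\ell B$, and $u\in\m^\ell$ by (F3). This is a contradiction.

\smallskip
\noindent\emph{Case 2: $K=R/\m$ has characteristic $0$.}
The assertion depends only on the ring $R/\m^L$, which by Cohen's theorem is $T_K=K[x_1,\dots,x_d]/(x)^L$. So we work in $T_K$. Put $\fq=J+(x)^\ell$ and $\fd=\fb^n+(x)^\ell$, choose generators $b_1,\dots,b_r$ of $\fb$, and consider the eight ideals
\[
J^{hn},\quad J^{hn}+(cu),\quad \fd,\quad \fd+(u),\quad \fq,\quad \fq+c\fb,\quad \fq+(c),\quad \fb.
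\]
Their dimensions as vector spaces decide whether $cu\in J^{hn}$ and whether $u\in\fd$. They also decide whether $\fb=\fq:c$, since this means that $c\fb\subseteq\fq$ and $\dim T_K/\fb=\dim(\fq+(c))/\fq$.

Each of the eight ideals comes with generators that are products of the elements $x_i,y_j,b_e,c,u$. Its dimension is the rank of the matrix of coefficients of the multiples of these generators by the monomials in $x$ of degree less than $L$. Let $S\subseteq K$ be the subring generated by the coefficients of the $y_j,b_e,c,u$ and by the inverses of the nonzero minors of the eight matrices. As $S$ is a finitely generated $\mathbb Z$-algebra, its quotient $\kappa$ by a maximal ideal is a finite field.

Reducing coefficients gives elements $y_j,b_e,c,u$ of $T_\kappa$ for which all eight dimensions are unchanged. So $cu\in J^{hn}$ and $\fb=\fq:c$ hold in $T_\kappa$. Case 1, applied to $\kappa[[x_1,\dots,x_d]]$, shows that $u\in\fd$ in $T_\kappa$. Therefore $u\in\fd$ in $T_K$.
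\end{proof}

Next we let $\ell$ tend to infinity.

\begin{theorem}\label{thm.colon}
Let $R$ be a Noetherian regular ring, let $J\subseteq R$ be an ideal generated by $h\geq1$ elements, and let $c\in R$. Then $J^{hn}:c\subseteq(J:c)^n$ for every $n\geq1$.
\end{theorem}

\begin{proof}
Both sides commute with localization, so we may assume that $(R,\m)$ is local. By the Artin--Rees lemma there is an $a\geq0$ such that $\m^\ell\cap(c)\subseteq c\,\m^{\ell-a}$ holds in $R/J$ for all $\ell>a$. In $R$, this gives
\[
(J+\m^\ell):c\subseteq(J:c)+\m^{\ell-a}.
\]
If $cu\in J^{hn}$, then Proposition \ref{prop.finite} shows that $u\in(J:c)^n+\m^{\ell-a}$ for all $\ell>a$. By Krull's intersection theorem, $u\in(J:c)^n$.
\end{proof}

\begin{theorem}\label{thm.main}
Let $R$ be a Noetherian regular ring, let $h\geq1$, and let $I\subseteq R$ be a radical ideal whose minimal primes have height at most $h$. Then $I^{(hn)}\subseteq I^n$ for every $n\geq1$.
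\end{theorem}

\begin{proof}
Let $Q_1,\dots,Q_r$ be the minimal primes of $I$. Each $R_{Q_i}$ is regular of dimension at most $h$, so there are $y_{i,1},\dots,y_{i,h}\in I$ generating $IR_{Q_i}=Q_iR_{Q_i}$. Choose $e_i\notin Q_i$ lying in all the other minimal primes, and put
\[
y_j=\sum_{i=1}^re_iy_{i,j},\qquad J=(y_1,\dots,y_h)\subseteq I.
\]
Since $y_j\equiv e_iy_{i,j}$ modulo $Q_i^2$, Nakayama's lemma gives $JR_{Q_i}=Q_iR_{Q_i}$ for every $i$.

Let $u\in I^{(hn)}$. Then $u\in J^{hn}R_{Q_i}$ for every $i$, so the ideal $J^{hn}:u$ lies in no $Q_i$. By prime avoidance it contains an element $c$ outside all the $Q_i$. We have $J:c\subseteq I:c=I$, and so Theorem \ref{thm.colon} gives $u\in(J:c)^n\subseteq I^n$.
\end{proof}

\section{An example}

We end by showing what the construction of Section \ref{sec.roots} looks like in a small case.

\begin{example}
Take $R=\mathbb Z_2$, $L=2$ and $f=x$, and let $g=-1=(1,1,1,\dots)$. There is a single variable $t$, and
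\[
g+f\cdot[t]=(1+xt,\ 1+xt,\ \dots).
\]
So $D$ is the localization of $k[x,t]/(t^2+xt+1)$ at $(x,t-1)$, and $z=1+xt=t^2$. Thus $t^\sharp$ is a square root of $-1$ in the faithfully flat $\mathbb Z/4$-algebra $B$.
\end{example}

\end{document}
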